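\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\miss}{miss}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title{The Kostochka--Thomason theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a factor depending only on the dimension, how dense a simplicial complex can be without containing a complete homological minor. For every $k\ge1$ there is a constant $c_k$ such that any complex with $f_k>c_k\,t\sqrt{\log t}\,f_{k-1}$ has the complete $k$-dimensional complex on $t$ vertices as a homological minor, over any field. Here $f_i$ is the number of $i$-dimensional faces. The order $t\sqrt{\log t}$ is best possible for every $k$. This is the sharp form of a conjecture of Wagner.

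Without the logarithm, one still obtains a minor on $t$ vertices with almost all possible $k$-faces. We deduce a topological Tverberg theorem for arbitrary complexes: if $f_d>c_d\,r\,f_{d-1}$, then under every continuous map to $\R^d$ some $r$ pairwise disjoint faces have a common image point. The linear dependence on $r$ is optimal.
\end{abstract}

\section{Introduction}

A theorem of Mader~\cite{Mader} says that a graph of large enough average degree has the complete graph $K_t$ as a minor. Kostochka~\cite{Kostochka} and Thomason~\cite{Thomason} found how large the average degree must be: the threshold has order $t\sqrt{\log t}$. Their theorem turns a count of edges into topological information, and it is one of the basic quantitative tools of graph minor theory.

The most direct generalization to simplicial complexes fails. A $2$-dimensional complex on $n$ vertices can have $\Omega(n^{5/2})$ triangles, hence unboundedly many triangles per edge, without containing any triangulated sphere~\cite{BES}. Wagner~\cite{Wagner11,Wagner13} proposed to use chain maps instead, and called the resulting notion a \emph{homological minor}. Goaoc, Pat\'ak, Pat\'akov\'a, Tancer and Wagner~\cite{GPPTW} showed that this notion retains much geometric content. They proved that $\R^{2k}$ excludes a complete $k$-dimensional complex in this homological sense, and deduced that families of sets whose intersections have bounded Betti numbers have bounded Helly numbers. An excluded homological minor has since become a standard hypothesis in topological Helly-type theory~\cite{Patakova,GHP,ABG}.

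\subsection{Problem statement and results}

We study the extremal function of homological minors. Fix an arbitrary field $\FF$ of coefficients. Chain complexes of simplicial complexes and of spaces are augmented, with the empty simplex $\emptyset$ as generator in degree $-1$. Following~\cite{GPPTW}, we call a chain map \emph{nontrivial} if it sends $\emptyset$ to $\emptyset$.

\begin{definition}[\cite{Wagner11}]
A simplicial complex $K$ is a \emph{homological minor} of a simplicial complex $X$ if there is a nontrivial chain map $\gamma\colon C_*(K)\to C_*(X)$ such that, for any two disjoint faces $\sigma,\tau$ of $K$, no vertex of $X$ is used by both $\gamma(\sigma)$ and $\gamma(\tau)$.
\end{definition}

This relation is transitive, and subcomplexes are homological minors. Let $K_t^k$ be the $k$-skeleton of the simplex with vertex set $[t]=\{1,\dots,t\}$, and let $f_i(X)$ be the number of $i$-dimensional faces of $X$. Wagner conjectured that $f_k(X)/f_{k-1}(X)$ is bounded in terms of $k$ and $t$ when $K_t^k$ is not a homological minor of $X$. We find the order of magnitude of the best bound. It is the same in all dimensions.

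\begin{theorem}\label{t:main}
For every $k\ge1$ there is a constant $c_k$, independent of the field, with the following property. If $t\ge2$ and $X$ is a finite simplicial complex with
\[ f_k(X)>c_k\,t\sqrt{\log t}\;f_{k-1}(X), \]
then $K_t^k$ is a homological minor of $X$. For every $k$, the order $t\sqrt{\log t}$ is best possible.
\end{theorem}

The upper bound is the extreme case of a trade-off between the size and the density of a minor.

\begin{theorem}\label{t:tradeoff}
For every $k\ge1$ there is a constant $c_k$ with the following property. If $n\ge k+1$, $0<\eta\le1/2$ and
\[ f_k(X)>c_k\,n\sqrt{\log(1/\eta)}\;f_{k-1}(X), \]
then some subcomplex of $K_n^k$ with at least $(1-\eta)\binom n{k+1}$ faces of dimension $k$ is a homological minor of $X$.
\end{theorem}

Indeed, for $n=\max(t,k+1)$ and $\eta=n^{-(k+1)}$ no face can be missing. The proof of Theorem~\ref{t:tradeoff}, outlined in Subsection~\ref{ss:outline}, has two independent parts:
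\begin{itemize}
\item Every complex has a dense homological minor whose number of vertices is proportional to $f_k/f_{k-1}$ (Proposition~\ref{p:dense}). This replaces edge contraction, and loses only a constant factor however large and sparse $X$ is.
\item In a dense complex, contracting random blocks of $O_k(s)$ vertices lowers the proportion of missing faces to $2^{-\Omega_k(s^2)}$ (Proposition~\ref{p:amplify}).
\end{itemize}
We do not determine the leading constant in Theorem~\ref{t:main}, and our proof does not cover integer coefficients.

The lower bound in Theorem~\ref{t:main} adapts the random graph argument of Bollob\'as, Catlin and Erd\H{o}s~\cite{BCE}.

\begin{example}\label{ex:lower}
Let $t$ be large, let $n=\lfloor\frac t4\sqrt{\log t}\rfloor$, and let $G$ be the random graph on $n$ vertices with edge probability $1/2$. Let $X$ be the $k$-skeleton of its clique complex. With probability tending to $1$,
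\[ \frac{f_k(X)}{f_{k-1}(X)}=(1+o(1))\frac{n}{2^k(k+1)}. \]

Suppose that $\gamma$ exhibits $K_t^k$ as a homological minor of $X$. For a vertex $v$ of $G$, the vertices and edges of $K_t^k$ whose images use $v$ form an intersecting family. So either they all contain some $i\in[t]$, and we give $v$ such a color $i$, or they are the three edges of a triangle. In the second case we discard these three edges and color $v$ arbitrarily. Every vertex used by $\gamma(i)$ has color $i$. If the edge $ij$ is not discarded, then $\gamma(ij)$ uses only the colors $i$ and $j$, and the coefficients of $\partial\gamma(ij)=\gamma(j)-\gamma(i)$ on the vertices of color $j$ sum to $1$. Hence an edge of $G$ joins these two colors. Thus $G$ has a $t$-coloring in which at most $3n$ pairs of colors are not joined.

In any fixed coloring, at least $t/2$ color classes have size at most $2n/t$. The pairs of such classes fail to be joined independently, each with probability at least $2^{-(2n/t)^2}\ge t^{-1/4}$. By Chernoff's bound, the probability that at most $3n$ pairs fail is $\exp(-\Omega(t^{7/4}))$. There are only $t^n$ colorings. So, with probability tending to $1$, $K_t^k$ is not a homological minor of $X$ over any field.
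\end{example}

\subsection{Relation to previous work}

Theorem~\ref{t:main} continues three lines of research.
\begin{itemize}
\item For graphs, it is the theorem of Kostochka and Thomason. Thomason~\cite{Thomason01} later found the leading constant for ordinary graph minors. The plan of first finding a dense minor and then contracting random sets comes from the graph case; see~\cite{AKS} for a short proof of this kind.
\item Wagner~\cite{Wagner11} showed that a Linial--Meshulam random $k$-complex with large constant average degree has $K_t^k$ as a homological minor with high probability. This is the closest earlier result. We know of no published bound on $f_k/f_{k-1}$ for general complexes with an excluded homological minor when $k\ge2$. A different notion of minor, based on admissible contractions, is due to Nevo~\cite{Nevo}.
\item One can ask for a homeomorphic copy of a given complex. In $k$-complexes with $n$ vertices, $n^{k+1-\lambda_k}$ faces suffice for some small $\lambda_k>0$ and large $n$~\cite{KLNS,LNY}. As the example of the sphere shows, $O(n^k)$ faces do not.
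\end{itemize}
From~\cite{GPPTW} we take the idea of building a chain map through a barycentric subdivision, with spare vertices assigned to the faces. There the spare vertices are found with Ramsey's theorem. Here they are sampled at random, and they are shared among many faces, which is essential for a linear bound. The estimate in Lemma~\ref{l:cost} follows the sampling arguments of Clarkson and Shor~\cite{CS} and of Karger, Klein and Tarjan~\cite{KKT}.

\subsection{Further consequences}

\paragraph{Sparse minors.}
If the desired minor has small degrees, the logarithm depends only on these degrees. For graphs, results of this type are due to Myers and Thomason~\cite{MT} and to Reed and Wood~\cite{RW}.

\begin{corollary}\label{c:sparse}
Let $H$ be a complex of dimension at most $k$ with $t$ vertices, each lying in at most $\Delta\ge2$ faces. If $f_k(X)>c_k\,t\sqrt{\log\Delta}\,f_{k-1}(X)$, then $H$ is a homological minor of $X$.
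\end{corollary}

\paragraph{A Tverberg theorem for arbitrary complexes.}
The topological Tverberg theorem~\cite{BSS,Volovikov} finds $r$ disjoint faces with a common image point in any continuous map from a large simplex to $\R^d$. Versions are known for matroid complexes~\cite{BKM} and for complexes satisfying acyclicity conditions~\cite{HKTT}. Up to a constant factor, a condition on two face numbers is enough. The \emph{support} of a singular chain is the union of the images of its simplices.

\begin{theorem}\label{t:tverberg}
For every $d\ge1$ there is a constant $c_d$ with the following property. Let $r\ge2$ and let $X$ satisfy $f_d(X)>c_d\,r\,f_{d-1}(X)$. For every nontrivial chain map $g\colon C_*(X)\to C_*(\R^d)$ there are pairwise disjoint faces $\sigma_1,\dots,\sigma_r$ of $X$ such that the supports of $g(\sigma_1),\dots,g(\sigma_r)$ have a common point.
\end{theorem}

The theorem applies in particular to the chain map induced by a continuous map $|X|\to\R^d$. The linear dependence on $r$ is necessary, since $K_{r-1}^d$ has $f_d/f_{d-1}=(r-1-d)/(d+1)$ and has no $r$ disjoint nonempty faces.

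It also applies to set systems. Let $\mathcal F$ be a family of subsets of $\R^d$ whose nonempty intersections have trivial reduced homology in degrees below $d$. The \emph{hull} of a set is the intersection of the members of $\mathcal F$ containing it. Place the vertices of a $d$-dimensional complex $X$ anywhere in $\R^d$. Filling cycles one dimension at a time, as in~\cite[Section~3.2]{GPPTW}, gives a nontrivial chain map that sends each face into its hull. So if $f_d(X)>c_d\,r\,f_{d-1}(X)$, the hulls of some $r$ pairwise disjoint faces of $X$ meet.

\paragraph{Spaces with an excluded minor.}
A \emph{homological almost-embedding}~\cite{GPPTW} of a complex in a space is a nontrivial chain map that sends disjoint faces to singular chains with disjoint supports. Its existence passes to homological minors. Hence, if $K_t^k$ has none in some space, then every complex that has one in that space satisfies $f_k\le c_k\,t\sqrt{\log t}\,f_{k-1}$. By the homological van Kampen--Flores theorem of~\cite{GPPTW}, this applies to $\R^{2k}$ with $\FF=\Z_2$ and $t=2k+3$. For piecewise linear embeddings in $\R^{2k}$, Adiprasito~\cite{Adiprasito} gives the much better constant $k+2$ by other methods.

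\subsection{Proof outline}\label{ss:outline}

Suppose that we had disjoint vertex sets $B_1,\dots,B_m$ in $X$, and linear operators $h_i$ that behave like cones: $\partial h_i+h_i\partial$ is the identity in degrees below $k$, and $h_i$ adds only vertices of $B_i$ to a chain. Then the chains $h_{i_0}h_{i_1}\cdots h_{i_j}(\emptyset)$, for $i_0<\dots<i_j$, would exhibit $K_m^k$ as a homological minor.

Such operators rarely exist. In Section~\ref{s:cones} we create one by adding formal cells to the chain complex of $X$. The price is that $\emptyset$ is no longer a cycle. A substitute for it can be extracted from any $k$-face that is not \emph{blocked} by a new cell. The number of blocked faces is bounded by a weight, initially of order $m f_{k-1}$. Creating an operator for a random set $B$ multiplies the expected weight by a constant.

Creating $m$ operators one after another would cost a factor exponential in $m$. In Section~\ref{s:dense} we instead give each face $J$ of $K_m^k$ its own operator, built on top of those of the subsets of $J$ only. Each $J$ then involves boundedly many steps, so a typical $k$-face of $X$ is unblocked for most $J$. Composing the operators along flags turns these sets $J$ into a dense minor.

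In Section~\ref{s:amplify} we group the vertices of this dense minor into blocks of size $O_k(s)$. In a graph, it suffices to find one edge between two connected blocks. In higher dimension we must fill a cycle, and an attempt to cone off a given cycle from a random block can fail with probability $2^{-O(s)}$. This would only give $t\log t$. We show that all cycles can be filled consistently as soon as the relevant unions of blocks are dense \emph{on average}. Once a few atypical blocks are discarded, this weaker condition fails with probability $2^{-\Omega(s^2)}$.

Section~\ref{s:tverberg} derives Theorem~\ref{t:tverberg} from the dense minor by a fixed point argument.

\subsection{Notation}

Simplicial complexes are finite and contain the empty face. We write $Y[S]$ for the subcomplex of $Y$ induced on $S$. The symbol $C_*$ denotes oriented simplicial chains for a complex and singular chains for a space. Logarithms are in base $2$, and the value of $c_k$ may change from one statement to another.

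A \emph{flag} of $Y$ is a sequence $J_1\subsetneq\dots\subsetneq J_\ell$ of nonempty faces. The flags are the faces of the barycentric subdivision $\sd Y$. The \emph{subdivision operator} $C_*(Y)\to C_*(\sd Y)$ is the usual nontrivial chain map, which sends a face $J$ to a signed sum of flags of subsets of $J$. For background we refer to~\cite{Hatcher}.

All minors that we construct have the following form. There are pairwise disjoint sets $S_i$, one for each vertex $i$ of the minor, and a nontrivial chain map $\gamma$ such that $\gamma(J)$ uses only vertices of
\[ S_J:=\bigcup_{i\in J}S_i. \]
Such a map clearly sends disjoint faces to vertex-disjoint chains.

\section{Formal cones}\label{s:cones}

In this section and the next, $X$ is a complex of dimension $k\ge1$ with vertex set $V$. We fix an orientation of each face and a linear order on the $k$-faces.

\subsection{Enlargements}

\begin{definition}
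An \emph{enlargement} of $X$ is a finite-dimensional chain complex $A$ with a basis of homogeneous elements, called \emph{cells}, and a set $\supp e\subseteq V$ for each cell $e$, such that:
\begin{itemize}
\item[(E1)] Every face of $X$, including $\emptyset$, is a cell of the usual degree and is its own support. The remaining cells, called \emph{auxiliary}, have degree at most $k-1$; negative degrees are allowed.
\item[(E2)] Every cell occurring in $\partial e$ has its support contained in $\supp e$.
\item[(E3)] The projection $A\to C_*(X)$ that sends the auxiliary cells to zero is a chain map.
\end{itemize}
The support of a chain of $A$ is the union of the supports of the cells occurring in it. A $k$-face $\sigma$ of $X$ is \emph{blocked} in $A$ if some cell of degree $k-1$ has support equal to $\sigma$.
\end{definition}

The complex $C_*(X)$ is an enlargement with no blocked faces. In a general enlargement, the boundary of a face of $X$ may involve auxiliary cells, and $\emptyset$ need not be a cycle.

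\begin{lemma}\label{l:residue}
If some $k$-face $\sigma$ is not blocked in $A$, then $A$ contains a cycle $\omega$ of degree $-1$ that has empty support and projects to the generator $\emptyset$ of $C_{-1}(X)$.
\end{lemma}

\begin{proof}
For a chain $x$ and $I\subseteq V$, let $x^I$ be the part of $x$ on the cells with support exactly $I$. Choose faces $\sigma=\sigma_k\supset\sigma_{k-1}\supset\dots\supset\sigma_{-1}=\emptyset$ with $\dim\sigma_j=j$. Put $x_k=\sigma$ and $x_{j-1}=(\partial x_j)^{\sigma_{j-1}}$.

We claim that $(\partial x_j)^{\sigma_j}=0$ for all $j$. For $j=k$ this holds because $\sigma$ is not blocked. Suppose it holds for some $j\ge0$. Then all cells of $\partial x_j$ have supports properly contained in $\sigma_j$. By (E2), only those with support $\sigma_{j-1}$ contribute to $(\partial\partial x_j)^{\sigma_{j-1}}$. Hence $(\partial x_{j-1})^{\sigma_{j-1}}=(\partial\partial x_j)^{\sigma_{j-1}}=0$.

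The chain $x_{-1}$ has empty support, so the claim says that it is a cycle. By (E3) and induction, $x_j$ projects to $\pm\sigma_j$. We take $\omega=\pm x_{-1}$.
\end{proof}

\subsection{Coning towards a set of vertices}

Let $A$ be an enlargement, with boundary operator $\partial$, and let $B\subseteq V$. Let $T$ be the set of $k$-faces $\sigma$ such that
\begin{equation}\label{e:T}
\partial\sigma\notin\operatorname{span}\{\partial\tau:\ \tau\text{ is a $k$-face preceding $\sigma$, and }\tau\subseteq\sigma\cup B\}.
\end{equation}
For every $k$-face $\sigma$ there is a linear combination $\varphi(\sigma)$ of faces of $T$ contained in $\sigma\cup B$ with $\partial\varphi(\sigma)=\partial\sigma$. This follows by induction along the order, because $\tau\subseteq\sigma\cup B$ implies $\tau\cup B\subseteq\sigma\cup B$. We fix one such choice for each pair $(A,B)$.

Let $D\subseteq A$ be the subcomplex spanned by $T$ and by all cells of degree less than $k$. Extending $\varphi$ by the identity in degrees less than $k$, we get a chain map $\varphi\colon A\to D$.

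We define a complex $A^B$ by adding to $A$ a new cell $\bar e$ for every cell $e$ of $D$, with
\[ \deg\bar e=\deg e-1,\qquad \supp\bar e=(\supp e)\setminus B. \]
The bar is extended linearly, and the boundary operator of $A^B$ is
\[ \partial'a=\partial a+\overline{\varphi(a)}\quad(a\in A),\qquad \partial'\bar y=-\overline{\partial y}\quad(y\in D). \]
Up to a shift in degree, this is the mapping cone of $\varphi$. Define linear maps $\pi,h\colon A^B\to A$ by
\[ \pi(a+\bar y)=a,\qquad h(a+\bar y)=y. \]

\begin{lemma}\label{l:cone}
The complex $A^B$ is an enlargement of $X$, and $\pi$ is a chain map. The map $h$ raises degrees by one and satisfies:
\begin{itemize}
\item[(i)] $\partial h(x)+h(\partial'x)=\pi(x)$ for every chain $x$ of degree at most $k-1$;
\item[(ii)] $\supp h(x)\subseteq\supp x\cup B$ for every chain $x$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\partial'\partial'a=\overline{\varphi(\partial a)}-\overline{\partial\varphi(a)}=0$ and $\partial'\partial'\bar y=0$. The formulas show that $\pi$ is a chain map, which gives (E3). The new cells have degree at most $k-1$, which gives (E1). Condition (E2) follows from (E2) for $A$ and from $\supp\varphi(e)\subseteq\supp e\cup B$.

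For $a\in A$ the left side of (i) is $\varphi(a)$, which equals $a$ in degrees at most $k-1$. For $\bar y$ it is $\partial y-\partial y=0$. Statement (ii) follows from the definition of $\supp\bar e$.
\end{proof}

\subsection{The cost of a random cone}

Fix $0<p<1$. For $W\subseteq V$ define the \emph{weight}
\[ w(A,W)=\sum_{e}p^{|\supp e|-(k+1)}, \]
where $e$ ranges over the cells of degree $k-1$ whose support is contained in $W$. A cell that blocks a face contributes $1$. So at most $w(A,W)$ of the $k$-faces of $X[W]$ are blocked in $A$.

\begin{lemma}\label{l:cost}
Fix $A$ and $W$, and let $B\subseteq W$ contain each element of $W$ independently with probability $p$. Then
\[ \E\,w(A^B,W)\le(1+2^{k+1})\,w(A,W). \]
\end{lemma}

\begin{proof}
All sums over $\sigma$ below run over the $k$-faces of $X[W]$. By~\eqref{e:T}, the event $\sigma\in T$ depends only on $B\setminus\sigma$. It is therefore independent of $B\cap\sigma$.

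Again by~\eqref{e:T}, the boundaries of the faces of $T$ contained in $B$ are linearly independent. By (E2), they lie in the span of the cells of degree $k-1$ with support in $B$. So there are at most as many such faces as such cells. Taking expectations gives
\[ p^{k+1}\sum_\sigma\Pr[\sigma\in T]\le p^{k+1}\,w(A,W). \]

The new cells counted in $w(A^B,W)$ are the cells $\bar\sigma$ with $\sigma\in T$ and $\sigma\subseteq W$. Such a cell contributes $p^{-|\sigma\cap B|}$, and $\E\,p^{-|\sigma\cap B|}=(2-p)^{k+1}$. By independence, their expected total contribution is
\[ (2-p)^{k+1}\sum_\sigma\Pr[\sigma\in T]\le2^{k+1}\,w(A,W).\qedhere \]
\end{proof}

\section{Dense minors of linear size}\label{s:dense}

\begin{proposition}\label{p:dense}
Let $a_k=2^{(k+1)^2+1}(k+1)!\,(1+2^{k+1})^{k+1}$. If $m\ge k+1$, $0<\eps<1$ and
\[ \eps f_k(X)>a_k\,m\,f_{k-1}(X), \]
then $X$ has a homological minor $Y\subseteq K_m^k$ with more than $(1-\eps)\binom m{k+1}$ faces of dimension $k$.
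\end{proposition}

We may replace $X$ by its $k$-skeleton. We construct an enlargement for each face of $K_m^k$, then choose $Y$, and finally define the chain map.

\subsection{One enlargement for each face}

\paragraph{The random sets.}
Put $p=1/(2m)$ and $V_1=V$. In round $j=1,\dots,k+1$ we split $V_j$ into sets $B_{1,j},\dots,B_{m,j}$ and $V_{j+1}$. Independently of the others, each vertex of $V_j$ goes to each $B_{i,j}$ with probability $p$, and to $V_{j+1}$ with probability $1/2$. The sets $S_i=\bigcup_jB_{i,j}$ are pairwise disjoint. For a nonempty face $J$ of $K_m^k$ put
\[ B_J=B_{\min J,\,|J|}\subseteq S_J. \]

\paragraph{Definition of $A_J$.}
A chain complex with a basis can be specified by giving the coboundary of each cell, that is, the transpose of the boundary matrix. Since $\pi\colon A^B\to A$ is a chain map, passing from $A$ to $A^B$ leaves the coboundary of every old cell unchanged. This allows us to glue enlargements along their common cells.

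We define enlargements $A_J$ for $J\in K_m^k$ by induction on $|J|$, starting with $A_\emptyset=C_*(X)$. Suppose that $A_J$ is defined for all faces $J$ of a subcomplex $L\subseteq K_m^k$. Let $A(L)$ have as cells all cells of these $A_J$, each with the support and the coboundary that it received when it was created. For $J\ne\emptyset$, let $\dot J$ be the complex of proper subsets of $J$, and set
\[ A_J=A(\dot J)^{B_J}. \]
Cells created for different sets $J$ are regarded as distinct.

By induction, the cells of $A_J$ are the faces of $X$ and the cells created for nonempty subsets of $J$, and each has its original coboundary in $A_J$. Thus, for $J\in L$, the span of the cells of $A_J$ is closed under the coboundary operator of $A(L)$, which agrees there with that of $A_J$. Every cell of $A(L)$ lies in some such $A_J$. Hence the coboundary operator of $A(L)$ squares to zero, and $A(L)$ is an enlargement. For the same reason, the coordinate projection $A(L)\to A(L')$ is a chain map whenever $L'\subseteq L$. This includes the projections $A(L)\to A_J$ for $J\in L$. We write $\pi$ for all these projections; none of them enlarges supports. Let
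\[ h_J\colon A_J\to A(\dot J) \]
be the map from Lemma~\ref{l:cone}.

\subsection{Choice of the minor}

Let $|J|=j\ge1$, and condition on the rounds before round $j$. This fixes $V_j$ and $A(\dot J)$, while $B_J$ contains each element of $V_j$ independently with probability $p$. Every cell of $A(\dot J)$ belongs to $A_{J\setminus\{i\}}$ for some $i\in J$, and $V_{j+1}\subseteq V_j$. Applying Lemma~\ref{l:cost} and then removing the conditioning, we get
\[ \E\,w(A_J,V_{j+1})\le(1+2^{k+1})\sum_{i\in J}\E\,w(A_{J\setminus\{i\}},V_j). \]
Since $w(A_\emptyset,V_1)=2mf_{k-1}(X)$, every $J$ of size $k+1$ satisfies
\begin{equation}\label{e:weight}
\E\,w(A_J,V_{k+2})\le(k+1)!\,(1+2^{k+1})^{k+1}\cdot2mf_{k-1}(X).
\end{equation}

Let $N$ be the number of $k$-faces of $X[V_{k+2}]$, so that $\E N=2^{-(k+1)^2}f_k(X)$. Let $N'$ be the number of pairs $(\sigma,J)$ in which $\sigma$ is such a face, $|J|=k+1$, and $\sigma$ is blocked in $A_J$. By~\eqref{e:weight} and the hypothesis of the proposition,
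\[ \E N'<\eps\binom m{k+1}\E N. \]
Fix an outcome with $N'<\eps\binom m{k+1}N$. Then some $k$-face $\sigma$ is blocked in $A_J$ for fewer than $\eps\binom m{k+1}$ sets $J$ of size $k+1$. Let $Y$ consist of the other sets of size $k+1$ and their subsets. It has the required number of $k$-faces, and $\sigma$ is not blocked in $A(Y)$.

\subsection{Construction of the chain map}

Let $\omega\in A(Y)$ be the cycle given by Lemma~\ref{l:residue}. For the empty flag put $x_{()}=\omega$. For a flag $F=(J_1\subsetneq\dots\subsetneq J_\ell)$ of $Y$ with $\ell\ge1$, define recursively
\[ x_F=h_{J_1}\bigl(\pi x_{F\setminus J_1}\bigr)\in A(\dot J_1), \]
where $\pi$ projects to $A_{J_1}$. This makes sense because $J_1\in\dot J_2$ if $\ell\ge2$, and $J_1\in Y$ if $\ell=1$. The chain $x_F$ has degree $\ell-1$. We claim that, in $A(\dot J_1)$,
\begin{equation}\label{e:boundary}
\partial x_F=\sum_{i=1}^{\ell}(-1)^{i-1}\,\pi x_{F\setminus J_i}.
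\end{equation}
The degree of $x_{F\setminus J_1}$ is $\ell-2\le k-1$, so Lemma~\ref{l:cone}(i) gives
\[ \partial x_F=\pi x_{F\setminus J_1}-h_{J_1}\bigl(\pi\,\partial x_{F\setminus J_1}\bigr). \]
If $\ell=1$, the last term vanishes because $\omega$ is a cycle. If $\ell\ge2$, induction shows that
\[ h_{J_1}\bigl(\pi\,\partial x_{F\setminus J_1}\bigr)=\sum_{i=2}^\ell(-1)^i\,h_{J_1}\bigl(\pi x_{F\setminus\{J_1,J_i\}}\bigr)=\sum_{i=2}^\ell(-1)^i\,x_{F\setminus J_i}. \]
This proves~\eqref{e:boundary}.

Sending $F$ to the projection of $x_F$ to $C_*(X)$ therefore defines a chain map $C_*(\sd Y)\to C_*(X)$. It is nontrivial because $\omega$ projects to $\emptyset$. Since $\omega$ has empty support, Lemma~\ref{l:cone}(ii) gives
\[ \supp x_F\subseteq B_{J_1}\cup\dots\cup B_{J_\ell}\subseteq S_{J_\ell}. \]
Composing with the subdivision operator, we obtain a nontrivial chain map $\gamma\colon C_*(Y)\to C_*(X)$ such that $\gamma(J)$ uses only vertices of $S_J$. So $Y$ is a homological minor of $X$, and Proposition~\ref{p:dense} is proved.\qed

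\section{From dense minors to complete minors}\label{s:amplify}

\subsection{Full complexes}

We keep $k$ fixed and use two measures of density. For a complex $Y$ and a nonempty finite set $S$, let $\miss(Y,S)$ be the probability that $\{v_0,\dots,v_k\}\notin Y$, where $v_0,\dots,v_k$ are independent uniform elements of $S$. We call $Y$ \emph{$\delta$-full on $S$} if its vertices lie in $S$ and, for every face $\tau$ with $0\le|\tau|\le k$, at most $\delta|S|$ elements $v\in S$ satisfy $\tau\cup\{v\}\notin Y$. We will use three simple facts.
\begin{itemize}
\item[(M1)] If $|S|\ge k+1$, then $\miss(Y,S)$ is at most the proportion of $(k+1)$-subsets of $S$ that are not in $Y$. To see this, extend $\{v_0,\dots,v_k\}$ at random to a set of size $k+1$.
\item[(M2)] If $\emptyset\ne S'\subseteq S$, then $\miss(Y,S')\le(|S|/|S'|)^{k+1}\miss(Y,S)$.
\item[(M3)] If $Y$ is $\delta$-full on $S$, then $\miss(Y,S)\le(k+1)\delta$. To see this, reveal the $v_i$ one at a time.
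\end{itemize}
A standard cleaning argument gives a converse to (M3).

\begin{lemma}\label{l:clean}
Let $0<\delta\le1$. If $\miss(Y,S)<(2^{-k}\delta)^{k+1}$, then $Y$ has a subcomplex that is $\delta$-full on $S$.
\end{lemma}

\begin{proof}
Put $\theta=2^{-k}\delta$. For $\tau\subseteq S$ with $|\tau|\le k+1$, let $q(\tau)$ be the probability that adding $k+1-|\tau|$ independent uniform elements of $S$ to $\tau$ gives a non-face. Call $\tau$ \emph{heavy} if $q(\tau)\ge\theta^{k+1-|\tau|}$. Non-faces are heavy and $\emptyset$ is not. So the sets of size at most $k+1$ with no heavy subset form a subcomplex $Y'$ of $Y$.

If $|\rho|\le k$, then $q(\rho)\ge|S|^{-1}\sum_{v\in S\setminus\rho}q(\rho\cup\{v\})$. Hence, if $\rho$ is not heavy, at most $\theta|S|$ elements $v$ make $\rho\cup\{v\}$ heavy. Now let $\tau\in Y'$ with $|\tau|\le k$. If $\tau\cup\{v\}\notin Y'$, then $\rho\cup\{v\}$ is heavy for some $\rho\subseteq\tau$. This happens for at most $2^k\theta|S|=\delta|S|$ elements $v$.
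\end{proof}

Proposition~\ref{p:dense}, (M1) and Lemma~\ref{l:clean} together give the following.

\begin{corollary}\label{c:full}
For $0<\delta\le1$ there is a constant $c(k,\delta)$ such that, if $m\ge k+1$ and $f_k(X)>c(k,\delta)\,m\,f_{k-1}(X)$, then $X$ has a homological minor that is $\delta$-full on $[m]$.
\end{corollary}

In a full complex, a cycle with few faces can be filled by a cone. This gives a version of the acyclic carrier theorem. Put
\[ \delta_*=\frac1{2(k+1)!}. \]

\begin{lemma}\label{l:carrier}
Let $P$ be a complex of dimension at most $k$. For each nonempty face $\theta$ of $P$, let $Y_\theta$ be a subcomplex of $Y$ that is $\delta_*$-full on some set. Suppose that $Y_{\theta'}\subseteq Y_\theta$ whenever $\theta\subseteq\theta'$. Then there is a nontrivial chain map $\mu\colon C_*(\sd P)\to C_*(Y)$ that sends each flag $\theta_0\subsetneq\dots\subsetneq\theta_j$ to a chain of $Y_{\theta_0}$.
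\end{lemma}

\begin{proof}
Put $\mu(\emptyset)=\emptyset$. We define $\mu(\Theta)$ for $\Theta=(\theta_0\subsetneq\dots\subsetneq\theta_j)$ by induction on $j$, as a chain with at most $(j+1)!$ faces. By induction and monotonicity, $z=\mu(\partial\Theta)$ is a cycle of $Y_{\theta_0}$ with at most $(j+1)!$ faces, each having $j\le k$ vertices. Since $(j+1)!\,\delta_*<1$, there is an element $v$ with $\tau\cup\{v\}\in Y_{\theta_0}$ for all faces $\tau$ of $z$. Let $\mu(\Theta)$ be the cone $v*z$, with the convention that $v*\tau=0$ if $v\in\tau$. Then $\partial(v*z)=z-v*\partial z=z$.
\end{proof}

\subsection{Contracting blocks}

The next lemma produces a minor from density assumptions alone. If $J'\subset J$, a full subcomplex on $S_J$ need not contain the one chosen on $S_{J'}$. It does contain most of it, and a second barycentric subdivision lets us work in the intersections.

\begin{lemma}\label{l:blocks}
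There is $\eps_k>0$ with the following property. Let $Y$ be a complex, let $S_1,\dots,S_n$ be pairwise disjoint nonempty sets of equal size, and let $L$ be a subcomplex of $K_n^k$. If $\miss(Y,S_J)\le\eps_k$ for every nonempty $J\in L$, then $L$ is a homological minor of $Y$.
\end{lemma}

\begin{proof}
Put $\delta_{k+1}=\delta_*$. For $j=k+1,\dots,1$ choose $\delta_{j-1}>0$ with
\[ (k+1)^{k+3}\,\delta_{j-1}<(2^{-k}\delta_j)^{k+1}, \]
and let $\eps_k=\delta_0$. For a nonempty flag $F$ of $L$, let $S(F)=S_J$, where $J$ is the smallest member of $F$. By induction on the number $j$ of members of $F$, we construct a subcomplex $Y_F\subseteq Y$ that is $\delta_j$-full on $S(F)$ and is contained in $Y_{F'}$ for every nonempty subflag $F'$ of $F$.

For $j=1$ we apply Lemma~\ref{l:clean} to $Y$. Let $j\ge2$, and let $F'$ be one of the $j\le k+1$ subflags with $j-1$ members. We have $S(F)\subseteq S(F')$ and $|S(F')|\le(k+1)|S(F)|$. By (M2) and (M3),
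\[ \miss(Y_{F'},S(F))\le(k+1)^{k+2}\,\delta_{j-1}. \]
So the intersection $Y'$ of these complexes $Y_{F'}$ satisfies $\miss(Y',S(F))\le(k+1)^{k+3}\delta_{j-1}$. Lemma~\ref{l:clean} applied to $Y'$ gives $Y_F$.

Lemma~\ref{l:carrier} with $P=\sd L$ now gives a nontrivial chain map $C_*(\sd\sd L)\to C_*(Y)$. Compose it with the two subdivision operators. The image of a nonempty face $J\in L$ is a sum of chains of complexes $Y_F$, where $F$ is a flag of subsets of $J$. It therefore uses only vertices of $S_J$.
\end{proof}

\subsection{Choosing the blocks}

\begin{proposition}\label{p:amplify}
There is $\delta=\delta(k)>0$ with the following property. For all $n\ge k+1$ and $0<\eta\le1/2$ there is an integer $m\ge n$ with $m=O_k\bigl(n\sqrt{\log(1/\eta)}\bigr)$ such that every complex $Y$ that is $\delta$-full on $[m]$ has a homological minor $L\subseteq K_n^k$ with at least $(1-\eta)\binom n{k+1}$ faces of dimension $k$.
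\end{proposition}

\begin{proof}
Choose $0<\alpha<1$ and a positive integer $M$, both depending only on $k$, such that
\begin{equation}\label{e:alpha}
2(k+1)\alpha+k/M\le(k+1)^{-(k+1)}\eps_k.
\end{equation}
Put $\delta=8^{-1/\alpha}$ and $m=4nMs$, where the integer $s>k$ is fixed in Step~3. Draw a uniformly random sequence of $m/2$ distinct elements of $[m]$. Cut it into $2nM$ consecutive \emph{pieces} of length $s$, and group these into $2n$ \emph{blocks} $S_1,\dots,S_{2n}$ of $M$ consecutive pieces each.

\medskip\noindent\textbf{Step 1: typical pieces.}
Let $0\le j\le k$. A piece $R$ \emph{rejects} a tuple in $[m]^j$ if the set $\tau$ of its entries is a face of $Y$, and more than $\alpha s$ elements $v\in R$ satisfy $\tau\cup\{v\}\notin Y$. Since $Y$ is $\delta$-full, a union bound over the sets of positions of these elements shows that a given piece rejects a given tuple with probability at most $2^s\delta^{\alpha s}=4^{-s}$.

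Call $R$ \emph{typical} if, for every $0\le j\le k$, it rejects at most $2^{-s}m^j$ tuples of $[m]^j$. In particular, a typical piece does not reject the empty tuple. By Markov's inequality, a given piece is atypical with probability at most $(k+1)2^{-s}$.

\medskip\noindent\textbf{Step 2: the quadratic exponent.}
Call a sequence $(R_0,\dots,R_k)$ of distinct pieces \emph{bad} if, for some $1\le j\le k$, the piece $R_j$ is typical and rejects more than $\alpha s^j$ tuples of $R_0\times\dots\times R_{j-1}$. We bound the probability of this for pieces in given positions.

Fix $j$ and condition on a typical value of $R_j$. Index the elements of each piece by $\Z/s\Z$. The cosets of the subgroup generated by $(1,\dots,1)$ partition $R_0\times\dots\times R_{j-1}$ into $s^{j-1}$ classes, each consisting of $s$ pairwise disjoint tuples. If more than $\alpha s^j$ tuples are rejected, then some class contains more than $\alpha s$ rejected tuples.

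Reveal any prescribed set of tuples from one class, one entry at a time. Each entry is uniform over at least $m/2$ remaining elements. So each tuple is rejected with conditional probability at most $2^{-s}m^j/(m/2)^j\le2^{k-s}$. A union bound over $j$, the classes and their subsets shows that the sequence is bad with probability at most
\[ k\,s^{k-1}\,2^s\,2^{(k-s)\alpha s}\le2^{-\alpha s^2/2}, \]
provided that $s$ is larger than a constant depending on $k$.

\medskip\noindent\textbf{Step 3: selecting $n$ blocks.}
Call a $(k+1)$-set $J\subseteq[2n]$ \emph{spoiled} if some sequence of pieces from $S_J$ is bad. Since $\binom{2n}{k+1}\le(2k+2)^{k+1}\binom n{k+1}$, the expected number of spoiled sets is at most
\[ \bigl(2(k+1)^2M\bigr)^{k+1}\,2^{-\alpha s^2/2}\binom n{k+1}. \]
Choose $s=O_k\bigl(\sqrt{\log(1/\eta)}\bigr)$ so that Step~2 applies, this expectation is at most $\frac\eta4\binom n{k+1}$, and $M(k+1)2^{-s}\le1/8$. The expected number of blocks with an atypical piece is then at most $n/4$. By Markov's inequality, some outcome has at most $\eta\binom n{k+1}$ spoiled sets and at least $n$ blocks consisting of typical pieces. Renumber so that $S_1,\dots,S_n$ are such blocks. Let $L$ consist of the unspoiled $(k+1)$-subsets of $[n]$ and their subsets.

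\medskip\noindent\textbf{Step 4: checking the density.}
Let $J$ be a $k$-face of $L$, and let $v_0,\dots,v_k$ be independent uniform elements of $S_J$. The probability that two of them lie in the same piece is at most $k/M$. Condition on their lying in given distinct pieces $R_0,\dots,R_k$. If $\{v_0,\dots,v_k\}\notin Y$, there is a first index $j$ with $\{v_0,\dots,v_j\}\notin Y$.

For each $j$, the piece $R_j$ rejects $(v_0,\dots,v_{j-1})$ with probability at most $\alpha$, since $R_j$ is typical and the sequence is not bad. If this tuple forms a face and is not rejected, then adding $v_j$ gives a non-face with probability at most $\alpha$. Hence
\[ \miss(Y,S_J)\le k/M+2(k+1)\alpha. \]
By~\eqref{e:alpha} and (M2), $\miss(Y,S_{J'})\le\eps_k$ for every nonempty $J'\subseteq J$. Lemma~\ref{l:blocks} shows that $L$ is a homological minor of $Y$.
\end{proof}

\subsection{Proofs of the extremal results}

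\begin{proof}[Proof of Theorems~\ref{t:tradeoff} and~\ref{t:main}]
Take $\delta$ and $m$ from Proposition~\ref{p:amplify}. If $c_k$ is large enough, Corollary~\ref{c:full} gives a homological minor $Y$ of $X$ that is $\delta$-full on $[m]$. Proposition~\ref{p:amplify} and transitivity give Theorem~\ref{t:tradeoff}. The upper bound in Theorem~\ref{t:main} is the case $n=\max(t,k+1)$, $\eta=n^{-(k+1)}$, and the lower bound is Example~\ref{ex:lower}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sparse}]
Apply Theorem~\ref{t:tradeoff} with $n=2t+k$ and $\eta=\frac12(2^{k+1}\Delta)^{-(k+1)}$. By (M1) and Lemma~\ref{l:clean}, $X$ has a homological minor $L$ that is $\frac1{2\Delta}$-full on $[n]$. We embed $H$ in $L$ one vertex at a time. When a vertex is placed, at most $\Delta$ faces of $H$ are completed, and each of them rules out at most $n/(2\Delta)$ images. Fewer than $n/2$ images are already in use. So an admissible image always exists.
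\end{proof}

\section{The Tverberg theorem}\label{s:tverberg}

To avoid the logarithm, we work directly with the dense minor. The argument fills small cycles by cones over a fine triangulation of the target, in the spirit of Gromov's proof of his overlap theorem~\cite{Gromov}.

\begin{proof}[Proof of Theorem~\ref{t:tverberg}]
Put $k=d$ and $m=2(d+1)^2r/\delta_*$. If $c_d$ is large enough, Corollary~\ref{c:full} gives a homological minor $Y$ of $X$ that is $(\delta_*/2)$-full on $[m]$. We may assume that $\dim Y\le d$. Let $\gamma\colon C_*(Y)\to C_*(X)$ exhibit this minor, and put $g'=g\circ\gamma$. A point in the support of $g'(J)$ lies in the support of $g(\sigma)$ for some face $\sigma$ occurring in $\gamma(J)$. It therefore suffices to find $r$ pairwise disjoint faces of $Y$ whose images under $g'$ have supports with a common point. Suppose that there are none.

\medskip\noindent\textbf{Avoiding a point.}
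Let $Q\subset\R^d$ be a $d$-simplex that contains the supports of all chains $g'(J)$. For $W\subseteq[m]$, let $Z_W$ be the union of the supports of $g'(J)$ over the nonempty faces $J\in Y$ disjoint from $W$. This set is compact. Given $x\in Q$, take a maximal family of pairwise disjoint faces $J$ with $x$ in the support of $g'(J)$. Its union $W$ has at most $(d+1)r$ elements, and $x\notin Z_W$. By compactness of $Q$, there is $\lambda>0$ such that every $x\in Q$ has a set $W_x$ with
\[ |W_x|\le(d+1)r\qquad\text{and}\qquad\dist(x,Z_{W_x})>2\lambda. \]

Let $P$ be a triangulation of $Q$ whose simplices have diameter less than $\lambda$. For a nonempty face $\theta$ of $P$, obtain $Y_\theta$ from $Y$ by deleting the sets $W_x$ for all vertices $x$ of $\theta$. At most $(d+1)^2r=\delta_*m/2$ vertices are deleted, so $Y_\theta$ is $\delta_*$-full on $[m]$. Let $\mu\colon C_*(\sd P)\to C_*(Y)$ be the chain map given by Lemma~\ref{l:carrier}.

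\medskip\noindent\textbf{Returning to simplicial chains.}
There is a nontrivial chain map $a\colon C_*(Q)\to C_*(\sd P)$ that sends each singular chain into the smallest subcomplex containing its support. We recall the construction. First apply the chain map from the proof of~\cite[Proposition~2.21]{Hatcher}, which does not enlarge supports, to pass to singular simplices that each lie in the open star of a vertex. For such a simplex, the smallest subcomplex containing its image is a cone. The acyclic carrier theorem then provides the map to $C_*(\sd P)$.

\medskip\noindent\textbf{The trace.}
Consider the nontrivial chain map
\[ \psi=a\circ g'\circ\mu\colon C_*(\sd P)\to C_*(\sd P). \]
Let $\Theta=(\theta_0\subsetneq\dots\subsetneq\theta_j)$ be a nonempty face of $\sd P$, and let $x$ be a vertex of $\theta_0$. The chain $\mu(\Theta)$ avoids $W_x$, so $g'(\mu(\Theta))$ is supported in $Z_{W_x}$. Every simplex of $\psi(\Theta)$ thus lies within distance $\lambda$ of $Z_{W_x}$, whereas $\Theta$ lies within distance $\lambda$ of $x$. So $\Theta$ does not occur in $\psi(\Theta)$.

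It follows that $\psi$ has trace $0$ in every degree $j\ge0$, and trace $1$ in degree $-1$. But the augmented complex $C_*(\sd P)$ is acyclic, so the alternating sum of these traces is $0$ by the Hopf trace formula. This is a contradiction.
\end{proof}

\end{document}
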